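\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[Dynamical phase transitions in the exclusion process]
{Four is the critical dimension for the large deviations of local additive functionals of the symmetric simple exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider time averages of local functions of the symmetric simple exclusion process on $\bb Z^d$, $d\ge3$, and prove that their large deviations rate functions are all strictly convex if and only if $d\ge5$. In dimensions $3$ and $4$, the time during which a fixed large ball is vacant undergoes a first order dynamical phase transition. In dimension $d\ge5$, every local potential has a unique square-integrable ground state, which gives the limit of the empirical measure of the conditioned process. The occupation time of a single site has no transition in any dimension $d\ge3$.
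\end{abstract}

\maketitle

\section{Introduction}

In the symmetric simple exclusion process, the large deviations of the occupation time of a site have speed $\sqrt t$ in dimension $1$, $t/\log t$ in dimension $2$, and $t$ in dimension $d\ge3$ \cite{l,cll}. In the first two cases one knows how the system produces the deviation: it deforms the hydrodynamic density profile if $d=1$, and the polar profile if $d=2$. Landim, Chang and Lee \cite{lcl}, who completed the proof in dimension $2$, raised the question of which empirical measure plays this role in higher dimensions.

The natural candidate is the time average of the Dirac mass at the whole configuration. Its large deviations principle follows from general arguments, recalled below. These arguments do not tell whether a deviation is produced by a single stationary regime, or by different regimes which coexist and last for very long times. We show in this article that the answer changes at dimension four. If $d\ge5$, there is a single regime, for every local observable and every level. If $d=3$ or $4$, there is coexistence for an observable as simple as the time during which a fixed ball is empty.

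Here is a heuristic explanation. Holding the density near the origin away from equilibrium creates a tail of order $|x|^{2-d}$ in the density profile. Reshaping this tail at distance $r$ takes a time $r^2$ and has a cost of order $r^{4-d}$. A switch between two regimes of duration $t$ should therefore cost $\sqrt t$ if $d=3$, $\log t$ if $d=4$, and a constant if $d\ge5$, while the choice of the switching time brings an entropy $\log t$. The same competition governs the long-range Ising chains of Dyson \cite{d} and Fr\"ohlich and Spencer \cite{fs}, and the spin-boson model \cite{sp}. Dimension $4$ corresponds to the borderline interaction $1/t^2$.

The exclusion process is not a Gaussian bath, and it cannot be integrated out as in \cite{sp}. We use two inequalities instead. The first one, Lemma \ref{rot}, comes from the rotation symmetry of the generator \cite{ss}. It provides the energy estimate for a multiscale argument, which is adapted from Duminil-Copin, Garban and Tassion \cite{dgt}. The second one, Lemma \ref{mark}, states that a marked site keeps one half of its Dirichlet form in the presence of any local potential. It leads to a compactness argument of the kind used for ground states of quantum fields \cite{gll}.

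The closest earlier results concern hitting times. Asselah and Dai Pra \cite{ad1,ad2} and Asselah and Ferrari \cite{af} studied the process conditioned to avoid an increasing local event. For particular events, such as the occupation of the origin, they obtained square-integrable densities and sharp tail estimates in dimension $d\ge5$. No monotonicity is assumed here. Dynamical phase transitions are known for currents of driven systems when the size of the system diverges \cite{bd,bgl}. To our knowledge, none was known for a fixed local function of the symmetric exclusion process. For recent work on additive functionals in low dimensions, see \cite{st,gyz}.

\section{Notation and results}

Throughout the article $d\ge3$ and $0<\alpha<1$. Let $\nu$ be the Bernoulli product measure of density $\alpha$ on $\Omega=\{0,1\}^{\bb Z^d}$, and let $\<\cdot,\cdot\>$, $\|\cdot\|$ be the scalar product and the norm of the real space $L^2(\nu)$. For a nearest-neighbor bond $b=\{x,y\}$, let $\eta^b$ be the configuration $\eta$ with the values at $x$ and $y$ exchanged, and let $(T_bf)(\eta)=f(\eta^b)$. The generator and the Dirichlet form of the exclusion process are
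\[
L\;=\;\sum_b (T_b-1)\;,\qquad D(f)\;=\;\sum_b D_b(f)\;,\qquad D_b(f)\;=\;\tfrac12\,\|T_bf-f\|^2\;.
\]
We write $\bb P$, $\bb E$ for the stationary process $(\eta_s)_{s\in\bb R}$ with marginal $\nu$.

A function is local if it depends on finitely many coordinates. A \emph{state} is a local function $f$ with $\|f\|=1$, and $\<V\>_f$ stands for $\<f,Vf\>$. For a local function $V$, set
\[
\Lambda(V)\;=\;\sup\big\{\<V\>_f-D(f) : f \text{ is a state}\big\}\;.
\]
Define the empirical measure and its rate functional by
\[
\mu_t\;=\;\frac1t\int_0^t\delta_{\eta_s}\,ds\;,\qquad \mc I(\mu)\;=\;\sup_{V \text{ local}}\{\mu(V)-\Lambda(V)\}\;.
\]
Probability measures on $\Omega$ carry the weak topology. The following statement belongs to the general theory of reversible processes \cite{ds}; for the occupation time it is due to Landim \cite{l}.

\begin{proposition}\label{ldp}
The measure $\mu_t$ satisfies a large deviations principle with speed $t$ and rate functional $\mc I$. In particular, for every local function $F$, the time average $\mu_t(F)$ satisfies one with rate function
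\[
\Upsilon_F(a)\;=\;\sup_{\lambda\in\bb R}\{\lambda a-\Lambda(\lambda F)\}\;,
\]
and $t^{-1}\log\bb E[\exp\int_0^tF(\eta_s)\,ds]\to\Lambda(F)$.
\end{proposition}

Let $B_R=\{x\in\bb Z^d:|x|\le R\}$, where $|\cdot|$ is the Euclidean norm, and let
\[
F_R(\eta)\;=\;\prod_{x\in B_R}[1-\eta(x)]\;.
\]
Thus $\mu_t(F_R)$ is the fraction of time during which the ball is vacant. Denote by $\omega_d$ the area of the unit sphere of $\bb R^d$, and set
\[
\vartheta\;=\;\arcsin\sqrt\alpha\;,\qquad \kappa\;=\;(d-2)\,\omega_d\,\vartheta^2\;.
\]
The next two theorems are the main results.

\begin{theorem}\label{low}
Let $d=3$ or $4$, and fix $0<\ve<1/4$. For every sufficiently large $R$ there is $\lambda_R>0$ with the following properties.

{\rm(a)} The rate function is affine on $[\ve,1-\ve]$:
\[
\Upsilon_{F_R}(a)\;=\;\lambda_R\,a-\Lambda(\lambda_RF_R)\;,\qquad \ve\le a\le1-\ve\;.
\]
Equivalently, the derivative of $\lambda\mapsto\Lambda(\lambda F_R)$ jumps over this interval at $\lambda_R$.

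{\rm(b)} For every $a\in[\ve,1-\ve]$ and every $s>0$,
\[
\lim_{t\to\infty}\bb P\Big[\,\frac1t\int_0^t\big|F_R(\eta_{r+s})-F_R(\eta_r)\big|\,dr>\ve\;\Big|\;\mu_t(F_R)\ge a\Big]\;=\;0\;.
\]
Moreover, $\lambda_R/R^{d-2}\to\kappa$ as $R\to\infty$.
\end{theorem}

\begin{remark}
The radius $R$ is large but fixed, and the lag $s$ in {\rm(b)} is arbitrary. The conditioned process thus has long-range order in time. The constant $\kappa$ appears in the hydrodynamic computation of the survival probability of a target \cite{mvk}.
\end{remark}

\begin{theorem}\label{high}
Let $d\ge5$, and let $V$, $W$, $F$ be local functions.

{\rm(a)} $\Lambda(V)$ is a simple eigenvalue of $L+V$ in $L^2(\nu)$, with a normalized eigenfunction $\psi_V>0$, and
\[
\lim_{t\to\infty}e^{-t\Lambda(V)}\,\bb E\Big[\exp\int_0^tV(\eta_s)\,ds\Big]\;=\;\<1,\psi_V\>^2\;.
\]

{\rm(b)} The function $\theta\mapsto\Lambda(V+\theta W)$ is differentiable, with derivative $\<\psi_V,W\psi_V\>$ at $0$. The measure $\psi_V^2\,\nu$ is the unique maximizer of $\mu(V)-\mc I(\mu)$.

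{\rm(c)} $\Upsilon_F$ is strictly convex on $[\min F,\max F]$. If $\nu(F)<a<\max F$, there is $\lambda>0$ such that, conditionally on $\{\mu_t(F)\ge a\}$, $\mu_t$ converges in probability to $\psi_{\lambda F}^2\,\nu$.
\end{theorem}

\begin{corollary}
The rate function $\Upsilon_F$ is strictly convex on $[\min F,\max F]$ for every local function $F$ if and only if $d\ge5$.
\end{corollary}

The ball in Theorem \ref{low} cannot be reduced to a point.

\begin{theorem}\label{site}
For every $d\ge3$, the function $\lambda\mapsto\Lambda(\lambda\eta(0))$ is differentiable on $\bb R$ and real analytic on $\bb R\setminus\{0\}$. The rate function of the occupation time of the origin is strictly convex on $[0,1]$.
\end{theorem}

Section \ref{s3} contains the proof of Proposition \ref{ldp} and some elementary estimates. In Section \ref{s4} we describe the states of nearly optimal energy, and in Section \ref{s5} we bound the cost of a switch between them. Theorems \ref{low}, \ref{high} and \ref{site} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}. The last two sections rely only on Section \ref{s3}.

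\section{The rate functional}\label{s3}

Local functions form a core for $L$ \cite{lig}. Hence $\Lambda(V)$ is the top of the spectrum of $L+V$, and by the Feynman--Kac formula
\begin{equation}\label{fk0}
\bb E\Big[\exp\int_0^tV(\eta_s)\,ds\Big]\;\le\;e^{t\Lambda(V)}\;.
\end{equation}
The process is ergodic, because a function with $D(f)=0$ is constant by the Hewitt--Savage law.

\begin{proof}[Proof of Proposition \ref{ldp}]
The space of probability measures on $\Omega$ is compact, so the upper bound follows from \eqref{fk0} and Chebyshev's inequality. Set $\mc I_0(f^2\nu)=D(f)$ for strictly positive states $f$, and $\mc I_0=\infty$ elsewhere. This functional is convex, and its Legendre transform is $\Lambda$ because $D(|f|)\le D(f)$. Therefore $\mc I$ is its lower semicontinuous envelope, and it is enough to prove the lower bound, with $\mc I_0$, at the measures $f^2\nu$.

The process with exchange rates $T_bf/f$ started from $f^2\nu$ is reversible and ergodic. On $[0,t]$, its density with respect to $\bb P$ is $f(\eta_0)f(\eta_t)\exp\{-\int_0^t(Lf/f)(\eta_s)\,ds\}$. For this process, by the ergodic theorem, $\mu_t\to f^2\nu$ and the logarithm of the density is $tD(f)+o(t)$. This gives the lower bound. The other assertions follow from the contraction principle, convexity and Varadhan's lemma.
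\end{proof}

Taking $f$ proportional to the indicator of $\{F=\max F\}$ or of $\{F=\min F\}$, we see that $\Upsilon_F$ is finite, and hence continuous, on $[\min F,\max F]$. Consequently,
\begin{equation}\label{lower}
\bb P[\mu_t(F)\ge a]\;\ge\;e^{-t\Upsilon_F(a)-o(t)}\;,\qquad \min F\le a<\max F\;.
\end{equation}

Let $\sigma(a)=a(1-a)$ and $\chi_x=[\eta(x)-\alpha]/\sqrt{\sigma(\alpha)}$. For a finitely supported $g:\bb Z^d\to\bb R$, write $\chi(g)=\sum_xg(x)\chi_x$. We also write $\Delta g(x)=\sum_{y\sim x}[g(y)-g(x)]$, $|\nabla_bg|=|g(x)-g(y)|$ for $b=\{x,y\}$, and $\|\nabla g\|^2=\sum_b|\nabla_bg|^2$.

Every $f$ has a unique decomposition $f=f_0+\chi_x\,\partial_xf$ in which $f_0$ and $\partial_xf$ do not depend on $\eta(x)$. This defines an operator $\partial_x$, whose adjoint is $\partial_x^*f=\chi_xf_0$. Set
\[
\gamma_f(x)\;=\;\|\partial_xf\|\;\le\;\|f\|\;.
\]
If $f$ is a state and $G$ does not depend on $\eta(x)$, then $\<f_0,\chi_xGf_0\>=0$, so that
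\begin{equation}\label{one}
|\<\chi_xG\>_f|\;\le\;C\,\|G\|_\infty\,\gamma_f(x)\;.
\end{equation}
For a bond $b=\{x,y\}$, expand
\begin{equation}\label{exp}
f\;=\;f_{00}+f_{10}\,\chi_x+f_{01}\,\chi_y+f_{11}\,\chi_x\chi_y\;,
\end{equation}
with coefficients independent of $\eta(x)$, $\eta(y)$. Then
\[
D_b(f)\;=\;\|f_{10}-f_{01}\|^2\;=\;\|\partial_xf-T_b\partial_yf\|^2\;\ge\;|\nabla_b\gamma_f|^2\;.
\]
By Hardy's inequality on $\bb Z^d$, $d\ge3$, every local function satisfies
\begin{equation}\label{hardy}
\sum_x\frac{\gamma_f(x)^2}{1+|x|^2}\;\le\;C\,D(f)\;.
\end{equation}

\section{Energy estimate}\label{s4}

We show in this section that, when $R$ is large, a nearly optimal state is a mixture of two macroscopic profiles. Let $\pi^R(u)=\eta(\lfloor Ru\rfloor)$, $u\in\bb R^d$. This is an element of the set of measurable functions $\bb R^d\to[0,1]$, which is compact and metrizable in the weak-$*$ topology. Denote by $\dot H^1$ the space of functions in $L^{2d/(d-2)}(\bb R^d)$ whose gradient is in $L^2$.

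\begin{lemma}\label{liminf}
Along a sequence $R\to\infty$, let $f_R$ be states with $D(f_R)=O(R^{d-2})$. Assume that the law of $(\pi^R,F_R)$ under $f_R^2\,\nu$ converges to the law of a pair $(\rho,\xi)$, with expectation $\mb E$. Let $v=\vartheta-\arcsin\sqrt\rho$. Then almost surely $v\in\dot H^1$, and $v=\vartheta$ on the unit ball if $\xi=1$. For every $M>0$,
\begin{equation}\label{li}
\liminf_{R\to\infty}R^{2-d}\sum_{b\subset B_{MR}}D_b(f_R)\;\ge\;\mb E\int_{|u|<M}|\nabla v|^2\,du\;.
\end{equation}
\end{lemma}

The proof is a static form of the energy estimate of \cite{lcl}.

\begin{proof}
Write $f=f_R$. Since $F_R\,\eta(x)=0$ for $x\in B_R$, we have $\xi\rho=0$ on the unit ball.

\step{A. Summation by parts.} Let $b=\{x,y\}$ and $T_bG=G$. The change of variables $\eta\to\eta^b$ and Schwarz's inequality give
\begin{equation}\label{ibp}
\big\<G\,[\eta(y)-\eta(x)]\big\>_f\;\le\;D_b(f)+\tfrac12\big\<G^2\,[\eta(y)-\eta(x)]^2\big\>_f\;.
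\end{equation}
Consider a vector field $H(u,\rho)=\sum_{i\le k}\zeta_i(\rho)H^i(u)$. Here the $H^i$ are smooth with compact support in $\{|u|<M\}$. The $\zeta_i\ge0$ add up to $1$, and they are smooth functions of finitely many integrals of $\rho$ against test functions. An exchange of two sites modifies $\zeta_i(\pi^R)$ by $O(R^{-d})$. Write $H_{x,j}=H_j(x/R,\pi^R)$ and apply \eqref{ibp} with $y=x+e_j$ and $G=(2R)^{-1}(1+T_b)H_{x,j}$. The left-hand side of \eqref{li} is then at least
\begin{equation}\label{li2}
-\,\mb E\int\rho\,\operatorname{div}H\,du\;-\;\limsup_{R\to\infty}\frac1{2R^d}\sum_{x,j}\big\<H_{x,j}^2\,[\eta(x+e_j)-\eta(x)]^2\big\>_f\;.
\end{equation}

\step{B. Replacement.} We have $[\eta(x+e_j)-\eta(x)]^2=\eta(x)+[1-2\eta(x)]\,\eta(x+e_j)$. Fix $\beta>0$ and $0<|z|\le\beta R$, and let $S_x$ be the exchange of the sites $x+e_j$ and $x+z$. Replacing $\eta(x+e_j)$ by $\eta(x+z)$ changes the expectation in \eqref{li2} by at most $C\|S_xf-f\|+O(R^{-d})$. Writing $S_x$ as a product of $O(|z|)$ nearest-neighbor exchanges, we get $\sum_x\|S_xf-f\|^2\le C|z|^2D(f)$. Only $O(R^d)$ sites $x$ contribute to \eqref{li2}, so the total error is at most $C\beta+o(1)$.

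Average over $z$. The resulting expression is, up to $o(1)$, the expectation of a continuous function of $\pi^R$. Letting $R\to\infty$ and then $\beta\to0$, we find that the $\limsup$ in \eqref{li2} equals $\mb E\int\sigma(\rho)|H|^2du$.

\step{C. Optimization.} By convexity of $|H|^2$, the expression \eqref{li2} is at least $\mb E\sum_i\zeta_i(\rho)\mc Q_i(\rho)$, where
\[
\mc Q_i(\rho)\;=\;-\int\rho\,\operatorname{div}H^i\,du-\int\sigma(\rho)|H^i|^2\,du\;.
\]
Approximating a measurable partition by the functions $\zeta_i$, we may replace this sum by $\max_{i\le k}\mc Q_i$. Let $(H^i)$ run through a sequence which is dense for the $C^1$ norm. The supremum of the $\mc Q_i$ is the integral over $\{|u|<M\}$ of $|\nabla\rho|^2/4\sigma(\rho)=|\nabla v|^2$, and \eqref{li} follows by monotone convergence. In particular $\nabla v\in L^2(\bb R^d)$, so that $v-c\in\dot H^1$ for some random constant $c$.

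\step{D. The value at infinity.} By \eqref{one}, $|\<\chi_x\chi_y\>_f|\le C\gamma_f(x)$ for $x\neq y$. By \eqref{hardy}, the average of $\gamma_f$ over $B_{MR}$ is at most $CM^{1-d/2}$. Hence the average of $\rho$ over $\{|u|<M\}$ converges to $\alpha$ in mean square as $M\to\infty$. This shows that $c=0$.
\end{proof}

Let $h(u)=\min\{1,|u|^{2-d}\}$, so that $\kappa=\vartheta^2\int|\nabla h|^2$. By Dirichlet's principle, in the setting of the lemma,
\begin{equation}\label{dir}
\int|\nabla v|^2\,du\;\ge\;\kappa\,\xi\;,\quad\text{with equality only if } \rho=\rho_\xi:=\sin^2\big(\vartheta\,[1-\xi h]\big)\;.
\end{equation}

\begin{corollary}\label{loc}
For every $\ell\in\bb R$, $R^{2-d}\Lambda(\ell R^{d-2}F_R)\to(\ell-\kappa)^+$. Consequently, if $\lambda\mapsto\Lambda(\lambda F_R)$ has at $\lambda_R$ a subgradient in $[\ve,1-\ve]$, then $\lambda_R/R^{d-2}\to\kappa$.
\end{corollary}

\begin{proof}
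Nearly optimal states satisfy $D(f)=O(R^{d-2})$, so the upper bound follows from \eqref{li} and \eqref{dir}. The state $f=1$ shows that the lower limit is nonnegative. Let $\tilde h$ be smooth and compactly supported, with values in $[0,1]$ and equal to $1$ on the unit ball. Set $\theta_x=\vartheta[1-\tilde h(x/R)]$, and let $f\ge0$ be such that $f^2\nu$ is the product measure with densities $\sin^2\theta_x$. Then $\<F_R\>_f=1$ and $D_b(f)=\sin^2(\theta_x-\theta_y)$. Optimizing over $\tilde h$ gives the lower bound $\ell-\kappa$. The last assertion follows by convexity.
\end{proof}

From here until Proposition \ref{multi}, we fix a sequence $R\to\infty$ and numbers $\lambda=\lambda_R$ such that
\begin{equation}\label{lam}
\lambda_R/R^{d-2}\;\longrightarrow\;\kappa\;.
\end{equation}
We write $F=F_R$, and define the excess energy of a state by
\[
\mc E(f)\;=\;D(f)-\lambda\<F\>_f+\Lambda(\lambda F)\;\ge\;0\;.
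\]
Since $\Lambda(\lambda F)\ge0$, for large $R$ we have
\begin{equation}\label{DE}
D(f)\;\le\;\mc E(f)+\lambda\<F\>_f\;\le\;\mc E(f)+2\kappa R^{d-2}\;.
\end{equation}

Fix a smooth function $\varphi:\bb R^d\to[0,1]$, equal to $1$ for $|u|\le1$ and to $0$ for $|u|\ge2$. Let $\varphi_r=\varphi(\cdot/r)$ and
\[
X_r\;=\;\chi(\Delta\varphi_r)\;.
\]
This observable measures the amplitude of the tail $|x|^{2-d}$ at distance $r$. For $M\ge2$, with $\Delta$ now the Laplacian of $\bb R^d$, set
\[
c_M\;=\;\frac1{\sqrt{\sigma(\alpha)}}\int(\Delta\varphi_M)\,(\rho_1-\alpha)\,du\;.
\]
We have $\rho_1-\alpha=-2\vartheta\sqrt{\sigma(\alpha)}\,h+O(h^2)$ and $\int h\,\Delta\varphi_M=-(d-2)\omega_d$. Hence $c_M\to2\vartheta(d-2)\omega_d>0$ as $M\to\infty$. For $M$ so large that $c_M>0$, let
\[
q=c_MR^{d-2}\;,\qquad Y=X_{MR}/q\;,\qquad \Xi=|Y-F|\;,\qquad D^M(f)=\sum_{b\not\subset B_{MR}}D_b(f)\;.
\]

\begin{proposition}\label{wells}
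Fix such an $M$, and $\delta>0$. There is a constant $C_1$ such that, for all large $R$ and all states $f$,
\begin{align}
q\,\<\Xi\>_f\;&\le\;\delta q+C_1\mc E(f)\;,\label{w1}\\
D^M(f)\;&\le\;2\kappa M^{2-d}R^{d-2}+C_1\mc E(f)\;.\label{w2}
\end{align}
\end{proposition}

\begin{proof}
Otherwise, one of the inequalities fails along a subsequence, for states $f_R$ and with $C_1\to\infty$. The function $\Xi$ is bounded uniformly in $R$. This bound and \eqref{DE} force $\mc E(f_R)=o(R^{d-2})$. Pass to a further subsequence and apply Lemma \ref{liminf}. By \eqref{DE},
\[
\limsup_{R\to\infty}R^{2-d}D(f_R)\;\le\;\kappa\,\mb E\,\xi\;.
\]
Comparing with \eqref{li} and \eqref{dir}, we get $\rho=\rho_\xi$ almost surely. By the definition of $c_M$, it follows that $\<\Xi\>_{f_R}\to0$. Subtracting \eqref{li} from the last display,
\[
\limsup_{R\to\infty}R^{2-d}D^M(f_R)\;\le\;\vartheta^2\int_{|u|>M}|\nabla h|^2\,du\;=\;\kappa M^{2-d}\;.
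\]
Thus both inequalities hold for large $R$, a contradiction.
\end{proof}

\section{Exponential estimates}\label{s5}

In this section $C_0$ denotes constants which depend only on $d$, $\alpha$ and $\varphi$. Constants denoted by $C_1$ may also depend on $M$, $\delta$ and the sequence \eqref{lam}, but not on $R$. The first lemma expresses that the density profile is nearly harmonic away from the ball.

\begin{lemma}\label{rot}
Let $w$ be finitely supported and equal to $0$ on $B_{MR}$. Assume that $|\nabla_bw|\le m/(1+|x|)$ whenever $x\in b$. For all large $R$ and all states $f$,
\[
\<\chi(\Delta w)\>_f\;\le\;\big(\tfrac12+C_1m\big)\,\mc E(f)+C_0\|\nabla w\|^2+C_0\,m\,M^{-1/2}R^{d-2}\;.
\]
\end{lemma}

\begin{proof}
The operators $A_x=\partial_x-\partial_x^*$ are antisymmetric, have norm $1$, and commute with each other. The operator $U=\exp\sum_xw(x)A_x$ is therefore orthogonal. It maps states to states and commutes with $F$.

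Fix $b=\{x,y\}$ and let $\beta_b=w(x)-w(y)$. Since $T_b$ commutes with $A_x+A_y$ and with $A_z$, $z\notin b$,
\[
U^{-1}T_bU\;=\;e^{-\beta_bA_x}T_be^{\beta_bA_x}\;=\;T_b+\beta_b\,(T_bA_x-A_xT_b)+O(\beta_b^2)
\]
in operator norm. In the notation \eqref{exp}, let $g=f_{10}-f_{01}$, so that $\|g\|^2=D_b(f)$. We have
\[
T_bf-f=-g\,(\chi_x-\chi_y)\;,\qquad A_xf=f_{10}+f_{11}\chi_y-f_{00}\chi_x-f_{01}\chi_x\chi_y\;.
\]
Hence
\[
\<f,(T_bA_x-A_xT_b)f\>\;=\;2\<T_bf-f,A_xf\>\;=\;2\<g,f_{00}+f_{11}\>\;.
\]
On the other hand, $\chi_x-\chi_y$ is odd under $T_b$. The odd part of $f$ is $g(\chi_x-\chi_y)/2$. Denoting the even part by $f^e$, we get
\[
\<\chi_x-\chi_y\>_f\;=\;\<g,(\chi_x-\chi_y)^2f^e\>\;=\;2\<g,f_{00}\>+O\big(\|g\|\,[\|f_{10}\|+\|f_{01}\|+\|f_{11}\|]\big)\;.
\]
The three norms in the bracket are bounded by $\gamma_f(x)+\gamma_f(y)$. Since $\sum_b\beta_b(\chi_x-\chi_y)=-\chi(\Delta w)$, summing over $b$ gives
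\begin{multline*}
\big|\mc E(Uf)-\mc E(f)-\<\chi(\Delta w)\>_f\big|\\
\le\;C_0\|\nabla w\|^2+C_0\sum_{b=\{x,y\}}|\beta_b|\sqrt{D_b(f)}\,[\gamma_f(x)+\gamma_f(y)]\;.
\end{multline*}
By Schwarz's inequality and \eqref{hardy}, the last sum is at most
\[
C_0m\sqrt{D^M(f)D(f)}\;\le\;C_0m\,\{M^{1/2}D^M(f)+M^{-1/2}D(f)\}\;.
\]
By \eqref{w2} and \eqref{DE}, this is bounded by $C_0mM^{-1/2}R^{d-2}+C_1m\,\mc E(f)$. To conclude, replace $w$ by $-2w$ and use $\mc E(Uf)\ge0$.
\end{proof}

For a nonnegative functional $G$ of the path on an interval $I=[s_0,s_1]$, define
\[
\mc N_I(G)\;=\;\sup_{\|f\|=\|g\|=1}\bb E\Big[f(\eta_{s_0})\;G\;e^{\int_I[\lambda F(\eta_s)-\Lambda(\lambda F)]\,ds}\;g(\eta_{s_1})\Big]\;.
\]
Events are identified with their indicators. The functional $\mc N_I$ is monotone and subadditive. Since $\Lambda(\lambda F)$ is the top of the spectrum of $L+\lambda F$,
\begin{equation}\label{n1}
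\mc N_I(1)\;=\;1\;.
\end{equation}
By the Markov property, if $G_1,\dots,G_k$ depend on non-overlapping intervals $I_1,\dots,I_k$ contained in $I$, then
\begin{equation}\label{n2}
\mc N_I(G_1\cdots G_k)\;\le\;\mc N_{I_1}(G_1)\cdots\mc N_{I_k}(G_k)\;.
\end{equation}
For a local function $W$, let
\[
\Gamma(W)\;=\;\sup_f\{\<W\>_f-\mc E(f)\}\;=\;\Lambda(\lambda F+W)-\Lambda(\lambda F)\;.
\]

\begin{lemma}\label{fk}
Let $W_s$ be local functions, piecewise constant in $s\in I$. Let $g_s$ be continuous and piecewise linear in $s$, supported in a fixed finite set, and such that $|\nabla_bg_s|\le1$. Write $G_s=\chi(g_s)$, and let $\dot G_s$ be its derivative in $s$. Then
\begin{multline*}
\log\mc N_I\Big(\exp\Big\{G_{s_0}(\eta_{s_0})-G_{s_1}(\eta_{s_1})+\int_I(W_s+\dot G_s)(\eta_s)\,ds\Big\}\Big)\\
\le\;\int_I\big\{\Gamma(W_s)+C_0\|\nabla g_s\|^2\big\}\,ds\;.
\end{multline*}
\end{lemma}

\begin{proof}
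By the Feynman--Kac formula, we have to bound the norm of the propagator of the equation $-\dot v=e^{G_s}\{L+\lambda F-\Lambda(\lambda F)+W_s\}e^{-G_s}v$. For a state $f$,
\[
\<f,e^{G_s}T_be^{-G_s}f\>\;=\;\<f,\cosh(G_s-T_bG_s)\,T_bf\>\;\le\;\<f,T_bf\>+C_0|\nabla_bg_s|^2\;.
\]
Hence $-\frac12\frac d{ds}\|v\|^2\le\{\Gamma(W_s)+C_0\|\nabla g_s\|^2\}\|v\|^2$, and the result follows from Gronwall's inequality.
\end{proof}

Let $s_0\in\bb R$, $r\ge2MR$, $n\ge1$, and $r_i=2^ir$. Denote by $\mc K^\pm(s_0,r,n)$ the event that
\[
\pm\,\frac1{r_i^2}\Big\{\int_{s_0}^{s_0+r_i^2}F(\eta_s)\,ds-\int_{s_0-r_i^2}^{s_0}F(\eta_s)\,ds\Big\}\;\ge\;\frac12\qquad\text{for all } 0\le i<n\;.
\]
It describes a switch at time $s_0$ which is visible on $n$ consecutive scales. The next estimate is where the assumption $d\le4$ is essential.

\begin{proposition}\label{kink}
Let $d\le4$. There is a choice of $M$ such that, for all large $R$ and all $s_0$, $r$, $n$ as above,
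\[
\mc N_I\big(\mc K^\pm(s_0,r,n)\big)\;\le\;e^{-nq/8}\;,\qquad I=[s_0-r_{n-1}^2,\,s_0+r_{n-1}^2]\;.
\]
\end{proposition}

\begin{proof}
Assume that $s_0=0$. Let $\phi_i(s)=\pm r_i^{-2}\operatorname{sgn}(s)\,\mb 1\{|s|\le r_i^2\}$ and $\phi=\sum_{i<n}\phi_i$. Then
\[
|\phi|=\sum_i|\phi_i|\le R^{-2}\;,\qquad \int|\phi|\,ds=2n\;,\qquad \int\phi^2\,ds\le C_0r^{-2}\;.
\]
On the event considered, $\int\phi(s)F(\eta_s)\,ds\ge n/2$. Define
\[
w_s=\sum_i\phi_i(s)\,(\varphi_{MR}-\varphi_{r_i})\;,\qquad g_s=\sum_i\Big(\int_{-\infty}^s\phi_i\Big)\,\Delta\varphi_{r_i}\;.
\]
Each $\phi_i$ has mean zero, so $g_s$ vanishes at both ends of $I$. Moreover,
\begin{equation}\label{dec}
q\,\phi F\;\le\;q\,|\phi|\,\Xi+\phi X_{MR}\;=\;W_s+\chi(\dot g_s)\;,\qquad W_s:=q\,|\phi(s)|\,\Xi+\chi(\Delta w_s)\;.
\end{equation}

The function $w_s$ satisfies the assumptions of Lemma \ref{rot} with $m=C_0|\phi(s)|$. Add the bound of that lemma to $|\phi(s)|$ times \eqref{w1}, taken with $\delta=1/16$. As $|\phi|\le R^{-2}$, the coefficient of $\mc E(f)$ is less than $1$ for large $R$. Therefore
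\[
\Gamma(W_s)\;\le\;C_0\|\nabla w_s\|^2+|\phi(s)|\,\big\{q/16+C_0M^{-1/2}R^{d-2}\big\}\;.
\]
Choose $M$ so large that $C_0M^{-1/2}\le c_M/16$. The time integral of the last term is then at most $nq/4$.

The supports of the gradients of the functions $\varphi_{r_i}$ have bounded overlap. Since $d\le4$,
\begin{align*}
\int\|\nabla w_s\|^2\,ds\;&\le\;C_0\Big\{r^{-2}(MR)^{d-2}+\sum_ir_i^{-2}\,r_i^{d-2}\Big\}\;\le\;C_0\,n\;,\\
\int\|\nabla g_s\|^2\,ds\;&\le\;C_0\sum_ir_i^2\,r_i^{d-6}\;\le\;C_0\,n\;.
\end{align*}
By \eqref{dec}, Lemma \ref{fk} and Chebyshev's inequality, the logarithm of the quantity to be estimated is at most $-nq/2+nq/4+C_0n$. This proves the proposition, because $q\to\infty$ with $R$.
\end{proof}

From now on $M$ is fixed as in Proposition \ref{kink}, and $\ell_0=(2MR)^2$.

\begin{lemma}\label{base}
Let $d\le4$ and $\ve_0>0$, and let $J$ be an interval of length $3\ell_0$. Let $E$ be the event that both $\int_JF(\eta_s)\,ds$ and $\int_J[1-F(\eta_s)]\,ds$ exceed $\ve_0\ell_0$. Then $\mc N_J(E)\to0$ as $R\to\infty$.
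\end{lemma}

\begin{proof}
Let $E_1=\{\int_J\Xi(\eta_s)\,ds\ge\ve_0\ell_0/8\}$. By \eqref{w1} with $\delta=\ve_0/48$, we have $\Gamma(q\,\Xi/C_1)\le\delta q/C_1$. Lemma \ref{fk} then gives
\[
\mc N_J(E_1)\;\le\;\exp\{-q\,\ell_0\,\ve_0/16C_1\}\;.
\]
On $E\setminus E_1$, the time spent in $\{\Xi\ge1/4\}$ is less than $\ve_0\ell_0/2$. Hence the process spends a time at least $\ve_0\ell_0/2$ in each of the sets $\{Y>3/4\}$ and $\{Y<1/4\}$. It follows that
\[
\mb 1\{E\setminus E_1\}\;\le\;\frac4{(\ve_0\ell_0)^2}\int_J\!\int_Je^{X_{MR}(\eta_s)-X_{MR}(\eta_{s'})-q/2}\,ds\,ds'\;.
\]
Apply Lemma \ref{fk} between the times $s$ and $s'$, with $W=0$ and $g=\pm\Delta\varphi_{MR}$. Since $\ell_0\|\nabla g\|^2\le C_0(MR)^{d-4}\le C_0$, we obtain $\mc N_J(E\setminus E_1)\le C_0\,\ve_0^{-2}e^{-q/2}$.
\end{proof}

\section{The phase transition}\label{s6}

Let $d\in\{3,4\}$ and $0<\ve<1/4$. Set $\ve_0=\ve/16$. Choose an integer $k_0\ge6$ such that the numbers $K_j=4^{k_0+j}$ satisfy $\sum_{j\ge0}7/K_j\le\ve_0$, and let $\ell_{j+1}=K_j\ell_j$. A \emph{$j$-block} is an interval $[k\ell_j,(k+1)\ell_j]$, and $k\in\bb Z$ is its index. For odd $n$, let $nI$ be the union of the $n$ consecutive blocks centered at $I$.

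We give a type $\xi\in\{0,1\}$ to some blocks, and call the others \emph{bad}. A $0$-block $I$ has type $\xi$ if $\int_{3I}|F(\eta_s)-\xi|\,ds\le\ve_0\ell_0$. A $(j+1)$-block $I$ has type $\xi$ if
\begin{itemize}
\item[(i)] the indices of any two bad $j$-blocks in $5I$ differ by at most $6$;
\item[(ii)] all the $j$-blocks in $3I$, with at most $7$ exceptions, have type $\xi$.
\end{itemize}
Three facts follow from the definition. First, by induction, the status of $I$ depends only on the path in $7I$. Second, two adjacent blocks $I$, $I'$ which are not bad have the same type, because $3I$ and $3I'$ share two blocks. Third, by induction, a $j$-block $I$ of type $\xi$ satisfies
\begin{equation}\label{pure}
\frac1{\ell_j}\int_I|F(\eta_s)-\xi|\,ds\;\le\;\ve_0+\sum_{i<j}\frac7{K_i}\;\le\;\frac\ve8\;.
\end{equation}
Let $p_j=\mc N_{7I}(I\text{ is bad})$, where $I$ is a $j$-block.

\begin{proposition}\label{multi}
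Assume \eqref{lam}. For all large $R$, $p_j\le K_j^{-3}$ for every $j\ge0$.
\end{proposition}

\begin{proof}
The case $j=0$ follows from Lemma \ref{base}. Let $I$ be a bad $(j+1)$-block. If (i) fails, $5I$ contains two bad $j$-blocks $I'$, $I''$ such that $7I'$ and $7I''$ do not overlap. By \eqref{n2}, this case contributes at most $25K_j^2p_j^2$ to $p_{j+1}$.

Assume that (i) holds. There is a bad $j$-block in $5I$, since otherwise all these blocks would have the same type and (ii) would hold. Let $J$ be the smallest interval containing the bad $j$-blocks of $5I$. Its length is at most $7\ell_j$. The $j$-blocks of $5I$ lying on one side of $J$ all have the same type. As (ii) fails for both values of $\xi$, both sides contain blocks of $3I$, and their types are opposite.

Let $s_0\in3I$ be the left end of $J$. Take $\tau=4^i\ell_j$ with $3\le i\le k_0+j$. The intervals $[s_0-\tau,s_0]$ and $[s_0,s_0+\tau]$ are contained in $5I$. By \eqref{pure}, the averages of $F$ over them differ by at least $1-\ve/4-7/64\ge1/2$, with a sign which does not depend on $i$. Thus one of the events $\mc K^\pm(s_0,8\sqrt{\ell_j},k_0+j-2)$ occurs. There are at most $6K_j$ choices for $s_0$ and the sign. By Proposition \ref{kink},
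\[
p_{j+1}\;\le\;25K_j^2\,p_j^2+6K_j\,e^{-(k_0+j-2)q/8}\;.
\]
If $R$ is large, the last term is at most $K_j^{-3}/128$ for every $j$. If $p_j\le K_j^{-3}$, the first term satisfies the same bound, because $K_j\ge4096$. Hence $p_{j+1}\le(4K_j)^{-3}=K_{j+1}^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
\step{A. The derivative jumps.} Suppose that, along a sequence $R\to\infty$, the function $\lambda\mapsto\Lambda(\lambda F_R)$ is differentiable at some point $\lambda_R$, with derivative $a_R\in[\ve,1-\ve]$. By Corollary \ref{loc}, condition \eqref{lam} holds. Fix $R$ so large that Proposition \ref{multi} applies.

Let $I$ be a $j$-block, and let $E$ be the event that the average of $F$ over $I$ differs from $a_R$ by at least $\ve/2$. We have $\Gamma(\theta F)=\theta a_R+o(\theta)$ as $\theta\to0$. By Lemma \ref{fk} and Chebyshev's inequality, $\mc N_I(E)\le2e^{-c\ell_j}$, with $c>0$ independent of $j$. By \eqref{pure}, the block $I$ is bad on the complement of $E$. In view of \eqref{n1},
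\[
1\;=\;\mc N_{7I}(1)\;\le\;2e^{-c\ell_j}+K_j^{-3}\;,
\]
which is false for large $j$.

Hence, for large $R$, the derivative of the convex function $\lambda\mapsto\Lambda(\lambda F_R)$ takes no value in $[\ve,1-\ve]$. By Corollary \ref{loc}, it takes values on both sides of this interval. There is therefore a point $\lambda_R$ whose subdifferential contains $[\ve,1-\ve]$, and $\lambda_R/R^{d-2}\to\kappa$. This proves (a) and the last assertion.

\step{B. Long-range order.} Apply Proposition \ref{multi} to this sequence $\lambda_R$, and fix a large $R$. Choose $j$ such that $s\le\ve\ell_j/4$ and $2p_j^{\ve/28}<1$. Let $E_t$ be the event that at least $\ve t/4\ell_j$ of the $j$-blocks $I$ with $7I\subset[0,t]$ are bad.

By \eqref{pure}, the integral of $|F(\eta_{r+s})-F(\eta_r)|$ over a block which is not bad is at most $\ve\ell_j/4+s\le\ve\ell_j/2$. So, for large $t$, the event in (b) is contained in $E_t$. On $E_t$, at least $\ve t/28\ell_j$ bad blocks have indices congruent modulo $7$. There are at most $2^{t/\ell_j}$ sets of blocks. By \eqref{n2},
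\[
\mc N_{[0,t]}(E_t)\;\le\;\big(2p_j^{\ve/28}\big)^{t/\ell_j}\;\le\;e^{-ct}
\]
for some $c>0$. Take $f=g=1$ in the definition of $\mc N$. Since $\lambda_R>0$, part (a) gives
\[
\bb P[E_t,\ \mu_t(F)\ge a]\;\le\;e^{-t[\lambda_Ra-\Lambda(\lambda_RF)]-ct}\;=\;e^{-t\Upsilon_F(a)-ct}\;.
\]
Together with \eqref{lower}, this proves (b).
\end{proof}

\section{Dimension five and higher}\label{s7}

Fix a local function $V$, and let $N$ be so large that $V$ depends only on the sites of $B_N$. Denote by $\mc H_N$ the finite-dimensional space of functions of these sites. Let $\Lambda_N$ be the maximum of $\<V\>_f-D(f)$ over the states in $\mc H_N$, and let $\psi_N\ge0$ be a maximizer. Then $\Lambda_N\uparrow\Lambda(V)$.

Consider a family $\Psi=(\Psi_x)_{x\in\bb Z^d}$ in $\mc H_N$ such that $\Psi_x$ does not depend on $\eta(x)$, and $\Psi_x=0$ for $x\notin B_N$. We regard it as a function of a configuration with one marked site. Set
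\begin{align*}
\mc D(\Psi)\;&=\;\sum_{b=\{x,y\}}\|\Psi_x-T_b\Psi_y\|^2\;,\\
\mc R(\Psi)\;&=\;\sum_x\Big\{\sum_{b\not\ni x}D_b(\Psi_x)+\<\Psi_x,(\Lambda_N-V)\Psi_x\>\Big\}\;.
\end{align*}
The form $\mc D$ accounts for the motion of the mark. The form $\mc R$ need not be nonnegative, since the bonds touching the mark have been removed. The next lemma bounds the loss.

\begin{lemma}\label{mark}
If $\Psi_x=0$ at every site $x$ on which $V$ depends, then
\[
\mc R(\Psi)+\mc D(\Psi)\;\ge\;\tfrac12\,\mc D(\Psi)\;.
\]
\end{lemma}

\begin{proof}
We treat the mark first as a particle and then as a hole. Define $\Phi_1,\Phi_0\ge0$ in $\mc H_N$ by
\[
\Phi_1^2\;=\;\frac1\alpha\sum_x\eta(x)\,\Psi_x^2\;,\qquad \Phi_0^2\;=\;\frac1{1-\alpha}\sum_x[1-\eta(x)]\,\Psi_x^2\;.
\]
For $i=0,1$, we have $\<\Phi_i,(\Lambda_N-V)\Phi_i\>=\sum_x\<\Psi_x,(\Lambda_N-V)\Psi_x\>$.

Fix $b=\{x,y\}$, and let $z\mapsto z^b$ be the transposition of $x$ and $y$. The difference $T_b\Phi_1-\Phi_1$ vanishes if $\eta(x)=\eta(y)$. By the triangle inequality in $\ell^2$,
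\[
(T_b\Phi_1-\Phi_1)^2\;\le\;\frac1\alpha\,\mb 1\{\eta(x)\ne\eta(y)\}\sum_z\eta(z)\,(T_b\Psi_{z^b}-\Psi_z)^2\;.
\]
The terms $z=x$ and $z=y$ have the same integral. The function $G=\Psi_x-T_b\Psi_y$ does not depend on $\eta(x)$. Hence
\[
D_b(\Phi_1)\;\le\;\sum_{z\notin b}D_b(\Psi_z)+\int[1-\eta(y)]\,G^2\,d\nu\;.
\]
In the same way,
\[
D_b(\Phi_0)\;\le\;\sum_{z\notin b}D_b(\Psi_z)+\int\eta(y)\,G^2\,d\nu\;.
\]
By the definition of $\Lambda_N$, we have $D(\Phi_i)+\<\Phi_i,(\Lambda_N-V)\Phi_i\>\ge0$. Adding these two inequalities gives $2\mc R(\Psi)+\mc D(\Psi)\ge0$.
\end{proof}

\begin{proposition}\label{decay}
Let $d\ge5$. There is a constant $C$, depending only on $d$ and on the support of $V$, such that for all $N$
\[
\sum_x|x|^{1/10}\,\|\partial_x\psi_N\|^2\;\le\;C\;.
\]
\end{proposition}

\begin{proof}
Write $\Psi_x=\partial_x\psi_N$ and $\gamma(x)=\|\Psi_x\|\le1$. Let $w\ge0$ vanish on the support of $V$. The Euler--Lagrange equation states that $\<(\Lambda_N-V-L)\psi_N,g\>=0$ for all $g\in\mc H_N$. Take $g=\sum_xw(x)^2\,\partial_x^*\Psi_x$.

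The operator $\partial_x$ commutes with $V$ if $w(x)\ne0$, and with $T_b$ if $x\notin b$. For $b=\{x,y\}$, we have $\partial_x(1-T_b)\psi_N=\Psi_x-T_b\Psi_y$. The equation becomes
\[
\mc R(w\Psi)+\mc D(w\Psi)\;=\;\sum_{b=\{x,y\}}|\nabla_bw|^2\,\<\Psi_x,T_b\Psi_y\>\;.
\]
By the triangle inequality, $\mc D(w\Psi)\ge\|\nabla(w\gamma)\|^2$. Lemma \ref{mark} therefore gives
\begin{equation}\label{agmon}
\tfrac12\,\|\nabla(w\gamma)\|^2\;\le\;\sum_x\gamma(x)^2\;\frac12\sum_{y\sim x}[w(y)-w(x)]^2\;.
\end{equation}

Choose $w(x)=|x|^s\,\mb 1\{|x|>r\}$ with $s=21/20$. As $|x|\to\infty$, the coefficient of $\gamma(x)^2$ on the right-hand side is $[s^2+o(1)]\,|x|^{2s-2}$. For the left-hand side, use the inequality $\|\nabla g\|^2\ge\sum_xg(x)^2(-\Delta\phi/\phi)(x)$, valid for positive $\phi$ and finitely supported $g$. With $\phi(x)=\max\{1,|x|\}^{1-d/2}$,
\[
\frac{-\Delta\phi}{\phi}(x)\;=\;\frac{(d-2)^2+o(1)}{4|x|^2}\;.
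\]
Now $(d-2)^2/8\ge9/8>s^2$. Hence, if $r$ is large enough, \eqref{agmon} yields
\[
\sum_{|x|>r+1}|x|^{2s-2}\gamma(x)^2\;\le\;C(r)\sum_{|x|\le r+1}\gamma(x)^2\;.
\]
This proves the proposition, since $\gamma\le1$ and $2s-2=1/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
\step{A. The ground state.} By the Efron--Stein inequality and Proposition \ref{decay}, the squared distance from $\psi_N$ to $\mc H_r$ is at most $\sum_{|x|>r}\|\partial_x\psi_N\|^2\le Cr^{-1/10}$. Thus all the $\psi_N$ belong to a compact subset of $L^2(\nu)$ which depends only on the support of $V$. The form $D$ is closed. Any limit point $\psi_V$ is therefore a normalized maximizer of $\<f,Vf\>-D(f)$ in the domain of the form, that is, an eigenfunction of $L+V$ with eigenvalue $\Lambda(V)$.

If $\psi$ is such an eigenfunction, so is $|\psi|$, because $D(|\psi|)\le D(\psi)$. A nonnegative eigenfunction satisfies $\psi\ge e^{-Ct}e^{tL}\psi$ for all $t$. By ergodicity, it is then either zero or strictly positive almost everywhere. Applying this to $|\psi|\pm\psi$, we see that every eigenfunction has a constant sign. Hence the eigenvalue is simple and $\psi_V>0$. The limit in (a) follows from the spectral theorem.

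\step{B. Differentiability.} The functions $\psi_{V+\theta W}$ lie in a fixed compact set, and their limit points as $\theta\to0$ are nonnegative maximizers for $V$. Hence $\psi_{V+\theta W}\to\psi_V$. By the variational formula,
\[
\theta\,\<\psi_V,W\psi_V\>\;\le\;\Lambda(V+\theta W)-\Lambda(V)\;\le\;\theta\,\<\psi_{V+\theta W},W\psi_{V+\theta W}\>\;.
\]
This gives the derivative in (b). The functional $\mu(V)-\mc I(\mu)$ attains its maximum $\Lambda(V)$, by compactness. Any maximizer satisfies $\theta\mu(W)\le\Lambda(V+\theta W)-\Lambda(V)$ for all $\theta$ and $W$, and is therefore equal to $\psi_V^2\,\nu$.

\step{C. The conditioned process.} If $\Upsilon_F$ were affine on an interval, with slope $\lambda$, every point of that interval would be a subgradient of $\Lambda(\,\cdot\,F)$ at $\lambda$. This is excluded by (b).

The derivative of $\Lambda(\,\cdot\,F)$ is continuous, equals $\nu(F)$ at $0$, and tends to $\max F$ at $+\infty$. So it equals $a$ at some $\lambda>0$, and $\Upsilon_F(a)=\lambda a-\Lambda(\lambda F)$. Let $m=\<\psi_{\lambda F},W\psi_{\lambda F}\>$ and $\delta>0$. By \eqref{fk0} and (b), as $\theta\downarrow0$,
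\begin{align*}
\frac1t\log\bb P[\mu_t(F)\ge a,\ \mu_t(W)\ge m+\delta]\;&\le\;\Lambda(\lambda F+\theta W)-\lambda a-\theta(m+\delta)\\
&=\;-\Upsilon_F(a)-\theta\delta+o(\theta)\;.
\end{align*}
Fix a small $\theta$ and compare with \eqref{lower}. The conditional probability of $\{\mu_t(W)\ge m+\delta\}$ tends to $0$. As $W$ is an arbitrary local function, (c) follows.
\end{proof}

\section{The occupation time}\label{s8}

We prove Theorem \ref{site} by a Lee--Yang argument. It rests on the fact, due to Borcea, Br\"and\'en and Liggett \cite{bbl}, that exchanges preserve zero-free regions. We include a proof of the version we need.

\begin{lemma}\label{ly}
Let $\bb D\subset\bb C$ be an open disc. Let $P(z,w)$ be affine in each variable and have no zero in $\bb D^2$. Then $(1-p)P(z,w)+pP(w,z)$ has no zero in $\bb D^2$, for every $0\le p\le1$.
\end{lemma}

\begin{proof}
A M\"obius map applied to both variables turns $P$ into a polynomial of the same kind, up to a symmetric nonvanishing factor. We may therefore assume that $\bb D$ is the unit disc and that $w=-z$. Write $P(\zeta,-\zeta)=c\,(1-\beta_1\zeta)(1-\beta_2\zeta)$, with $|\beta_i|\le1$. Each ratio $(1-\beta_iz)/(1+\beta_iz)$ has a positive real part. Hence $P(z,-z)/P(-z,z)\notin(-\infty,0]$.
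\end{proof}

\begin{proof}[Proof of Theorem \ref{site}]
Let $\bb D$ be the open disc with diameter $(-(1-\alpha)/\alpha,\,2)$. It contains the origin. There is thus an open sector $\Sigma\subset\{\operatorname{Re}\lambda<0\}$ around the negative real axis such that $e^{s\lambda}\bb D\subset\bb D$ for all $s\ge0$ and $\lambda\in\Sigma$.

For the exclusion process confined to $B_N$ and started from the Bernoulli measure, consider the polynomial
\[
P_t(z)\;=\;\bb E\Big[\,e^{\lambda\int_0^t\eta_s(0)\,ds}\prod_{x\in B_N}z_x^{\eta_t(x)}\Big]\;,\qquad\lambda\in\Sigma\;.
\]
The polynomial $P_0=\prod_x(1-\alpha+\alpha z_x)$ has no zero in $\bb D^{B_N}$. By Trotter's formula, $P_t$ is a limit of polynomials obtained from $P_0$ by the operations of Lemma \ref{ly} and by substitutions $z_0\to e^{s\lambda}z_0$. Both preserve the absence of zeros. Since $P_t(0)>0$, Hurwitz's theorem shows that $P_t(1,\dots,1)\ne0$.

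Let $N\to\infty$ and apply Hurwitz's theorem in the variable $\lambda$. We find that $Z_t(\lambda)=\bb E[\exp\{\lambda\int_0^t\eta_s(0)\,ds\}]$ has no zero in $\Sigma$. The functions $t^{-1}\log Z_t$ are analytic in $\Sigma$ and have nonpositive real part. By Proposition \ref{ldp}, they converge on the negative real axis. By Vitali's theorem, $\Lambda(\lambda\eta(0))$ is analytic for $\lambda<0$. Exchanging particles and holes gives the same conclusion for $\lambda>0$.

Finally, by \eqref{one} and \eqref{hardy}, $|\<\eta(0)\>_f-\alpha|\le C\sqrt{D(f)}$ for every state $f$. Hence $0\le\Lambda(\lambda\eta(0))-\alpha\lambda\le C\lambda^2$, which proves differentiability at $0$. Strict convexity of the rate function follows as in step C of Section \ref{s7}.
\end{proof}

\end{document}
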